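\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\def\Ran{\operatorname{Ran}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\supp{\operatorname{supp}}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Ex}{Example}

\title{Codimension of embedded and degenerate eigenvalues\\ for electrons with Coulomb repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent We consider $N$ electrons with their exact Coulomb repulsion in the field of fixed nuclei. Only the external potential is perturbed, and only in an arbitrarily small ball. We prove that the potentials for which a non-threshold eigenvalue is embedded in continuous spectrum of its own symmetry type form a set of infinite codimension. We also prove that every degeneracy has at least the codimension predicted by von Neumann and Wigner, so that in particular the non-crossing rule holds. No transversality or golden rule condition is assumed. Both results are false if the repulsion is omitted.
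\end{abstract}

\section{Introduction}\noindent
An embedded eigenvalue is a coincidence, and so is an eigenvalue whose multiplicity is higher than symmetry requires. One expects that a definite number of parameters must be adjusted to produce it. For an $n$-fold eigenvalue of a real operator, von Neumann and Wigner \cite{NW} found this number to be $n(n+1)/2-1$. For a simple eigenvalue in continuous spectrum of finite multiplicity, Agmon, Herbst and Maad Sasane \cite{AHM} showed that it is the multiplicity of the continuous spectrum.

Both counts presuppose that the allowed perturbations are rich enough at first order. This is hypothesis (H5) of \cite{AHM} and the transversality hypothesis of Arnold \cite{Ar}. A weaker condition of the same kind is Fermi's golden rule \cite{Si,FMS}. It can be verified when the perturbation may be an arbitrary function on configuration space, and in this way Agmon, Herbst and Skibsted \cite{AHS} proved that generalized $N$-body operators generically have no non-threshold embedded eigenvalues. For the corresponding results on multiple eigenvalues see \cite{Uh,Te,GK} and, in the presence of a finite symmetry group, the recent paper \cite{MS}. Further cases in which the codimension for an embedded eigenvalue is known are treated in \cite{DMS,JMT}. In \cite{DMS} it is infinite.

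For an atom or a molecule this freedom is not available. The repulsion between the electrons is fixed, and what can be varied is one function on $\mathbb R^3$, the external potential. The following example shows that the restriction matters. Let
\[
 h=-\Delta-\frac{2}{|x|}+v(x)\quad\text{in }L^2(\mathbb R^3),\qquad H=h\otimes I+I\otimes h .
\]
For $v=0$, the number $-\frac14-\frac19$ is a non-threshold embedded eigenvalue of $H$, on the symmetric as well as on the antisymmetric functions. For every small $v$ there is again such an eigenvalue nearby, common to both symmetry types. Thus both counts fail for non-interacting electrons, and a positive result has to make use of the interaction. For degeneracies, the question is a basic one in density functional theory, where it has been studied on finite lattices \cite{UK}.

In Sections \ref{S:main} to \ref{S:count} we show that with the Coulomb repulsion both counts are valid as lower bounds, for any number of electrons and any multiplicity. Since the continuous spectrum has infinite multiplicity, embedded eigenvalues have infinite codimension. See Theorem \ref{T:main}. In Section \ref{S:appl} we apply this to families of potentials and obtain the non-crossing rule. In Section \ref{S:thr} we include eigenvalues at thresholds, for a generic external potential. As far as we know, even generic non-degeneracy and generic absence of embedded eigenvalues had not been proved for these operators with the repulsion held fixed.

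We do not verify a first order condition. We show instead that a spectral identity which holds for all small external potentials must also hold for small local $N$-body potentials. Oscillating potentials imitate a change of the one-electron metric. A change of variables turns this into a deformation of the repulsion, which we continue analytically until it mixes a small cube. The result is a large family of two-body potentials, and further oscillations produce many-body potentials.

The proof uses several known tools: complex distortion \cite{BC,Hu}, the finite rank reduction of \cite{AHS,AHM}, laminates and oscillating test functions \cite{MT}, approximation by volume preserving flows \cite{BG}, and an argument with Jacobian minors which is familiar in real analytic geometry \cite{Wi}. The idea that external fields can make interacting electrons imitate other Hamiltonians appears, with strong fields and for a different purpose, in \cite{SV}.

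\section{Assumptions and main result}\label{S:main}\noindent
Let $N\ge2$. For a function $a$ on $\mathbb R^3$ we write $\hat a(x)=\sum_{i=1}^Na(x_i)$, where $x=(x_1,\dots,x_N)\in\mathbb R^{3N}$. For an open set $O$, we denote by $C_c^\infty(O)$ the real smooth functions with compact support in $O$, and by $C_0(O)$ their closure in the supremum norm. A function of $x$ is \emph{symmetric} if it is invariant under the permutation group $S_N$. We assume:
\begin{enumerate}
\item[(H1)] $v_0=-\sum_kZ_k|\cdot-R_k|^{-1}$ is a finite sum with $Z_k\in\mathbb R$ and $R_k\in\mathbb R^3$, and
\[
 H(v)=-\Delta+\hat v_0+\hat v+\sum_{i<j}\frac1{|x_i-x_j|}
\]
acts in $L^2(\mathbb R^{3N})$ with domain $W^{2,2}(\mathbb R^{3N})$.
\item[(H2)] $B\subset\mathbb R^3$ is an open ball, and $v$ belongs to a real Banach space $X$ which is continuously embedded in $C_0(B)$ and contains $C_c^\infty(B)$ as a dense subspace.
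\end{enumerate}
By the closed graph theorem, the inclusion of $C_c^\infty(B)$ in $X$ is continuous. Hence $X$ is separable.

For an irreducible representation $\alpha$ of $S_N$, let $\mathcal H_\alpha$ be the corresponding isotypic subspace of $L^2(\mathbb R^{3N})$, and let $H_\alpha(v)$ be the restriction of $H(v)$ to it. Electrons with total spin $S$ are described by the Young diagram whose two columns have lengths $N/2\pm S$. Let $H^{(n)}(v)$ be the operator with $n$ electrons, where $H^{(0)}=0$. By the HVZ theorem with symmetry \cite{JW}, the essential spectrum of $H_\alpha(v)$ is $[\Sigma_\alpha(v),\infty)$, where
\begin{equation}\label{E:HVZ}
 \Sigma_\alpha(v)=\min\{\inf\sigma(H^{(N-1)}_\beta(v));\ \beta\text{ occurs in }\alpha|_{S_{N-1}}\}.
\end{equation}
The set $\mathcal T(v)$ of \emph{thresholds} consists of the eigenvalues of $H^{(n)}(v)$, $0\le n<N$. It is closed and countable. Eigenvalues of $H(v)$ outside $\mathcal T(v)$ have finite multiplicity and exponentially decaying eigenfunctions \cite{PSS,FH}.

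If $\lambda<\Sigma_\alpha(v)$ or $\lambda\notin\mathcal T(v)$, let $n_\alpha(v,\lambda)$ be the number of copies of $\alpha$ in $\ker(H(v)-\lambda)$. Otherwise put $n_\alpha(v,\lambda)=0$. For electrons, $n_\alpha$ counts spin multiplets. We define
\[
 \nu(v,\lambda):=\sum_\alpha\frac{n_\alpha(n_\alpha+1)}2-1 .
\]
This is the number of conditions for a real symmetric matrix on the eigenspace, commuting with $S_N$, to be scalar.

\begin{Thm}\label{T:main}
Assume (H1) and (H2), and let $p\ge1$ be an integer. There is a countable union $\mathcal N_p$ of real analytic submanifolds of $X$ of codimension $p$ such that, for every $v\in X\setminus\mathcal N_p$:
\begin{enumerate}
\item[(i)] for every $\alpha$, the operator $H_\alpha(v)$ has no eigenvalue in $[\Sigma_\alpha(v),\infty)\setminus\mathcal T(v)$;
\item[(ii)] $\nu(v,\lambda)<p$ for every $\lambda\in\mathbb R$.
\end{enumerate}
\end{Thm}

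Since $p$ is arbitrary, (i) fails only on a set of infinite codimension. It is necessary to treat the symmetry types separately in (i), because a discrete eigenvalue of $H_\alpha(v)$ is stable even when it lies above $\Sigma_{\alpha'}(v)$ for another $\alpha'$.

\section{Some preliminary results}\label{S:prel}\noindent
We write $\langle f,g\rangle=\int\bar fg$ and $(f,g)=\int fg$. We shall use unique continuation \cite{Aro}: a solution of $(-\Delta+V)u=0$ in a connected open set, with $V$ locally bounded, vanishes identically if it vanishes to infinite order at a point. The Coulomb singularities do not disconnect open sets. Hence a solution of $(H(v)-\lambda)u=0$ in a connected open set is determined by its restriction to any ball.

Let $\zeta$ be a smooth vector field on $\mathbb R^3$ which vanishes on a ball containing $\overline B$ and the nuclei, and equals $x$ for large $|x|$. For small real $\theta$, conjugate $H(v)$ by the unitary change of variables $x_i\mapsto x_i+\theta\zeta(x_i)$. The result has the form
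\[
 H_\theta(v)=-\sum_i\nabla_i\cdot G_\theta(x_i)\nabla_i+\hat v_\theta+\hat v+\sum_{i<j}\gamma(x_i,x_j),
\]
where $G_\theta=I$ and $v_\theta=v_0$ on $B$, and
\[
 \gamma(x,y)=\bigl((x-y+\theta\zeta(x)-\theta\zeta(y))^2\bigr)^{-1/2}.
\]
This family continues analytically to small complex $\theta$. It is symmetric with respect to $(\cdot,\cdot)$, and $|\gamma(x,y)|\le C|x-y|^{-1}$.

Fix a pair $(v_*,\lambda_*)$ for which some $n_\alpha$ is positive. From here through Section \ref{S:count}, operators are restricted to the sum $\mathcal H$ of those $\mathcal H_\alpha$ for which $n_\alpha(v_*,\lambda_*)>0$. Let $m$ be the multiplicity of $\lambda_*$ in $\mathcal H$. We call a potential \emph{local} if it has the form $\hat u+U$ with $u\in C_0(B)$ and $U\in C_0(B^N)$ symmetric.

\begin{Prop}\label{P:dist}
There are a small $\theta\in i\mathbb R_+$ and a closed disc $D$ with center $\lambda_*$ and radius less than $1/2$ with the following properties. The spectrum of $H_\theta(v_*)$ in $D$ consists of the semisimple eigenvalue $\lambda_*$, of multiplicity $m$. If $W$ is a sufficiently small local potential, then $H(v_*)+W$ and $H_\theta(v_*)+W$ have the same real eigenvalues in $D$. These are semisimple and have the same multiplicities for both operators. Moreover,
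\[
 1_{B^N}(H(v_*)+W-z)^{-1}1_{B^N}=1_{B^N}(H_\theta(v_*)+W-z)^{-1}1_{B^N}
\]
for $z\in D$ with $\Im z>0$.
\end{Prop}

This is the Balslev--Combes theorem \cite{BC} in the form given for point nuclei by Hunziker \cite{Hu}. Local potentials commute with the distortion, so they need no regularity. On the subspaces $\mathcal H_\alpha$ with $\lambda_*<\Sigma_\alpha(v_*)$, ordinary analytic perturbation theory in $\theta$ suffices. We fix $\theta$ and $D$.

The first lemma says that the continuous spectrum has infinite multiplicity at every non-threshold energy. Let $L^2_s$ be the space with norm $\|\langle x\rangle^sf\|$. If $\lambda\notin\mathcal T(v)$ and $P$ is the eigenprojection of $H(v)$ at $\lambda$, the limit
\[
 \delta:=\lim_{\epsilon\downarrow0}\Im\,(H(v)-\lambda-i\epsilon)^{-1}(I-P)
\]
exists in $\mathcal L(L^2_1,L^2_{-1})$, by the limiting absorption principle for $H(v)+P$; see \cite{PSS,AHS}. The operator $\delta$ is nonnegative, and its range consists of solutions of $(H(v)-\lambda)u=0$.

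\begin{Lem}\label{L:rank}
Let $\lambda\in[\Sigma_\alpha(v),\infty)\setminus\mathcal T(v)$ and let $\Lambda\subset\mathbb R^3$ be an open cube. Then $1_{\Lambda^N}\delta\,1_{\Lambda^N}$ has infinite rank on $\mathcal H_\alpha$.
\end{Lem}

\begin{proof}
Suppose that the rank is finite. By the Schwarz inequality, $\delta$ annihilates a subspace of finite codimension in $L^2(\Lambda^N)\cap\mathcal H_\alpha$. Hence the functions $1_{\Lambda^N}\delta f$, $f\in L^2_1\cap\mathcal H_\alpha$, span a finite dimensional space. By unique continuation, $\delta$ itself has finite rank on $L^2_1\cap\mathcal H_\alpha$. We show that this is impossible.

Iterating \eqref{E:HVZ}, we find $0\le n<N$ and a constituent $\beta$ of $\alpha|_{S_n}$ such that $\Sigma_\alpha$ is a discrete eigenvalue of $H^{(n)}_\beta$. Let $\psi$ be a normalized eigenfunction. It decays exponentially in $W^{2,2}$ \cite{CT}. Since $\Sigma_\alpha$ is a threshold, $k:=(\lambda-\Sigma_\alpha)^{1/2}>0$.

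Write $x=(x',\rho\omega)$, where $x'\in\mathbb R^{3n}$, $\rho>0$, and $\omega$ is a unit vector in $\mathbb R^d$, $d=3(N-n)$. Fix $\omega^0$ whose components in $\mathbb R^3$ are nonzero and distinct. For $g$ smooth with support near $\omega^0$ and for $0\le\epsilon\le1$, put
\[
 u_\epsilon=\chi_1(\rho)\chi_2(|x'|/\rho)\,\psi(x')g(\omega)\,\rho^{-\frac{d-1}2}
 \exp\Bigl(ik\rho-\frac{ib(\omega)\log\rho+\epsilon\rho}{2k}\Bigr).
\]
Here $\chi_1$ is supported at large $\rho$ and equals $1$ near infinity, $\chi_2$ has small support and equals $1$ near $0$, and
\[
 b(\omega)=\sum_j\frac{n-\sum_lZ_l}{|\omega_j|}+\sum_{j<l}\frac1{|\omega_j-\omega_l|}.
\]
On $\supp u_\epsilon$, the part of the potential which is not contained in $H^{(n)}$ equals $b(\omega)/\rho+O(\langle x'\rangle\rho^{-2})$. Thus in $f_\epsilon:=(H(v)-\lambda-i\epsilon)u_\epsilon$ the terms of orders $1$, $\epsilon$ and $\rho^{-1}$ cancel, and
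\[
 \rho^{\frac{d-1}2}\|\langle x'\rangle f_\epsilon(\cdot,\rho\omega)\|
 \le C\Bigl(\epsilon^2+\frac\epsilon\rho+\frac{\log^2\rho}{\rho^2}\Bigr)e^{-\epsilon\rho/2k}
 \le C'\frac{\log^2\rho}{\rho^2}.
\]
By dominated convergence, $f_\epsilon\to f_0$ in $L^2_1$.

Let $\Pi_\alpha$ be the projection onto $\mathcal H_\alpha$. Every permutation outside $S_n$ moves $\supp u_\epsilon$ to a disjoint set, and $u_\epsilon$ has type $\beta$ under $S_n$. The character formula for $\Pi_\alpha$ therefore gives $\|\Pi_\alpha u_\epsilon\|^2=c\|u_\epsilon\|^2$, where $c>0$ depends only on $\alpha$ and $\beta$. Since $\|Pu_\epsilon\|$ stays bounded,
\[
 \langle\Pi_\alpha f_0,\delta\,\Pi_\alpha f_0\rangle
 =\lim_{\epsilon\downarrow0}\epsilon\|(I-P)\Pi_\alpha u_\epsilon\|^2=ck\|g\|^2 .
\]
As $f_0$ depends linearly on $g$, the rank of $\delta$ is infinite.
\end{proof}

The second lemma is local. It deals with the difficulty, well known in the presence of symmetry (compare \cite{MS}), that products of independent solutions need not be independent. Let $\Omega$ be a Euclidean ball and let $\mathcal O\subset C_0(\Omega)$ be open and nonempty. For $U\in\mathcal O$, let
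\[
 M_U=-\Delta+V+U+\sum_jc_j(U)W_j ,
\]
where the sum is finite, $V$ is continuous on $\overline\Omega$, the $W_j$ are smooth on $\overline\Omega$, and the $c_j$ are real analytic. An \emph{analytic solution} is a real analytic map $u:\mathcal O\to L^2(\Omega)$ with $M_Uu(U)=0$. A \emph{kernel} is a finite sum
\begin{equation}\label{E:kernel}
 \mathcal K(x,y)=\sum_s\bigl(u_s(x)u'_s(y)+u'_s(x)u_s(y)\bigr)
\end{equation}
formed from analytic solutions. Its \emph{density} is $\mathcal K(x,x)\in L^1(\Omega)$.

\begin{Lem}\label{L:dens}
If finitely many kernels are linearly independent for every $U\in\mathcal O$, then their densities are linearly independent for some $U\in\mathcal O$.
\end{Lem}

\begin{proof}
Suppose not. Near a point where the densities have maximal rank, they satisfy a nontrivial linear relation with analytic coefficients. After shrinking $\mathcal O$, we therefore have a kernel \eqref{E:kernel} which is nonzero and has density zero for every $U$. Fix a ball $\Omega'\Subset\Omega$ and choose $U\in\mathcal O$ such that $V+U$ is smooth on $\Omega'$. Write $M=M_U$.

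Let $a\in C_c^\infty(\Omega')$ equal $1$ on a ball $\Omega''$, and let $\xi$ be a unit vector. We denote by a dot the derivative at $U$ in the direction $ae^{i\xi\cdot x/\epsilon}$, defined by complex linearity. These directions are uniformly bounded. Hence $\dot c_j$ is bounded as $\epsilon\downarrow0$, and so is $\dot u$ in $L^2$ for each analytic solution $u$. We have
\[
 M\dot u=-ae^{i\xi\cdot x/\epsilon}u-\sum_j\dot c_jW_ju .
\]
Define differential operators by
\[
 A_{-1}=0,\qquad A_0=I,\qquad A_n=2i(\xi\cdot\nabla)A_{n-1}-MA_{n-2}.
\]
For any $l$, the function
\[
 \varrho_\epsilon=\dot u+e^{i\xi\cdot x/\epsilon}\sum_{n=0}^l\epsilon^{n+2}A_n(au)
\]
is bounded in $L^2$, and $M\varrho_\epsilon$ is bounded in $W^{l+1,2}_{loc}(\Omega')$. So $\varrho_\epsilon$ is bounded in $W^{l+3,2}_{loc}(\Omega')$, and $\int e^{-i\xi\cdot x/\epsilon}\varrho_\epsilon\chi=O(\epsilon^{l+3})$ for every test function $\chi$ on $\Omega'$.

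Now differentiate $\sum_su_su_s'=0$, integrate against $e^{-i\xi\cdot x/\epsilon}\chi$, and compare powers of $\epsilon$. With $\mathcal K_x=\mathcal K(x,\cdot)$, this gives
\begin{equation}\label{E:An}
 (A_n\mathcal K_x)(x)=0,\qquad x\in\Omega'',\ n\ge0 .
\end{equation}
Suppose that $\mathcal K_x$ vanishes to order exactly $n$ at $x$, with leading Taylor polynomial $h$. Since $M\mathcal K_x=0$, the polynomial $h$ is harmonic. The principal part of $A_n$ is $(2i\xi\cdot\nabla)^n$ modulo multiples of $\Delta$. Thus \eqref{E:An} says that $(2i)^nn!\,h(\xi)=0$ for every unit vector $\xi$, which is impossible. Hence $\mathcal K_x$ vanishes to infinite order at $x$ for every $x\in\Omega''$. Unique continuation in each variable gives $\mathcal K=0$, a contradiction.
\end{proof}

\section{Reduction to a single equation}\label{S:red}\noindent
Let $P_*$ be the Riesz projection of $H_\theta(v_*)$ at $\lambda_*$, and let $\mathcal H^{\pm1}$ be the Sobolev spaces of order $\pm1$ associated with $\mathcal H$. The operator $H_\theta(v_*)+P_*-z$ is invertible for $z\in D$. By duality and interpolation it is also invertible from $\mathcal H^1$ to $\mathcal H^{-1}$. Fix a neighborhood $\mathcal O_*$ of $v_*$ in $X$ in which this remains true, Proposition \ref{P:dist} applies, and $\partial D$ stays in the resolvent set.

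For $v\in\mathcal O_*$, let $z_1,\dots,z_m$ be the eigenvalues of $H_\theta(v)$ in $D$, with algebraic multiplicity. The power sums $\tau_k(v)=\sum_jz_j^k$ are analytic. The function
\[
 f_0=\sum_{k=1}^m\bigl|\tau_k/m-(\Re\tau_1/m)^k\bigr|^2
\]
vanishes if and only if all $z_j$ are equal to one real number.

Choose a countable set $\mathcal D\subset C_c^\infty(B)$, dense in $X$, whose elements are \emph{polynomials on the concentric ball $B'$ of half the radius}. For instance, one can multiply the polynomials with rational coefficients by a sequence of cutoff functions exhausting $B$. Let $\mathcal R$ be the algebra over $\mathbb Q$ generated by the real and imaginary parts of the $\tau_k$ and of all their iterated derivatives $\partial_w\cdots\partial_{w'}\tau_k$ in directions from $\mathcal D$. It is countable and contains $f_0$.

For $v\in\mathcal O_*$, let $r(v)\in\{0,1,\dots,\infty\}$ be the supremum of those $r$ for which there are $f_1,\dots,f_r\in\mathcal R$ and $w_1,\dots,w_r\in\mathcal D$ with
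\begin{equation}\label{E:minor}
 f_1(v)=\dots=f_r(v)=0,\qquad \det\bigl(\partial_{w_j}f_k(v)\bigr)_{j,k=1}^r\ne0 .
\end{equation}
Each such system defines an analytic submanifold of codimension $r$. Therefore $\{v\in\mathcal O_*;\ r(v)\ge p\}$ is contained in a countable union of submanifolds of codimension $p$. The main step in the proof of Theorem \ref{T:main} concerns the remaining points.

\begin{Prop}\label{P:key}
Let $v\in\mathcal O_*$, let $\lambda\in D$ be an eigenvalue of $H(v)$ of multiplicity $m$ in $\mathcal H$, and suppose that $r=r(v)<\infty$. Let $w_1,\dots,w_r$ be as in \eqref{E:minor}. Then there are an open cube $\Lambda\subset B$, whose closure contains no nucleus, and real analytic functions $c_1(U),\dots,c_r(U),\lambda(U)$, defined for small symmetric $U\in C_0(\Lambda^N)$, such that $c_j(0)=0$, $\lambda(0)=\lambda$, and $\lambda(U)$ is an eigenvalue of multiplicity $m$ of
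\[
 H(v)+U+\sum_{j=1}^rc_j(U)\hat w_j .
\]
\end{Prop}

The proof occupies this section and the next. Fix $v$ and $f_1,\dots,f_r$ as in \eqref{E:minor}. Extend $w_1,\dots,w_r$ to a finite list $w_1,\dots,w_l$ containing all directions which occur in chosen polynomial expressions for $f_1,\dots,f_r$.

By a \emph{pencil} we mean an affine map $(z,t)\mapsto L(z,t)$ from $\mathbb C\times\mathbb C^l$ to $\mathcal L(\mathcal H^1,\mathcal H^{-1})$. Pencils form a Banach space, normed by the sum of the norms of the coefficients. Our base point is
\[
 L_0(z,t)=H_\theta(v)-z+\sum_{j=1}^lt_j\hat w_j .
\]
Let $\mathcal U$ be a small open ball about $L_0$. For $L\in\mathcal U$, $z\in D$ and $t$ in a fixed small polydisc, the operators $L(z,t)+P_*$ have uniformly bounded inverses. The function
\[
 d_L(z,t)=\det\bigl(L(L+P_*)^{-1}\bigr)=\det\bigl(I-P_*(L+P_*)^{-1}P_*\bigr)
\]
then has $m$ zeros in $D$ and is bounded away from zero on $\partial D$. Let $\tau_k(L;t)$ be the power sums of these zeros. If $L=L_0+W$ with $W$ a bounded potential, the zeros are the eigenvalues of $H_\theta(v)+W+\sum_jt_j\hat w_j$.

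Replacing $\partial_{w_j}$ by $\partial/\partial t_j$, we obtain functions $f_k(L;t)$ for $0\le k\le r$ and real $t$. We shrink $\mathcal U$ and apply the implicit function theorem. By \eqref{E:minor}, the equations
\[
 f_k(L;(c,0))=0,\qquad k=1,\dots,r,
\]
have exactly one solution $c=c(L)$ in a fixed small closed ball of $\mathbb R^r$. It is real analytic in $L$, and $c(L_0)=0$. We define the real analytic function
\[
 F(L):=f_0(L;(c(L),0)),\qquad L\in\mathcal U .
\]

\begin{Lem}\label{L:F}
The function $F$ has the following properties.
\begin{enumerate}
\item[(a)] If $L,L'\in\mathcal U$ and $L'=SLS'$, where $S$ and $S'$ are invertible operators independent of $(z,t)$, then $F(L')=F(L)$.
\item[(b)] Let $L_n,L\in\mathcal U$. Suppose that for every smooth compactly supported $\psi\in\mathcal H$ there are $\psi_n\in\mathcal H^1$ such that $\psi_n\to\psi$ in $L^2$ and $L_n(z,t)\psi_n\to L(z,t)\psi$ in $\mathcal H^{-1}$ for all $(z,t)$. Then $F(L_n)\to F(L)$.
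\item[(c)] $F(L_0+\hat u)=0$ whenever $u\in C_0(B)$ and $L_0+\hat u\in\mathcal U$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) With $P'=S^{-1}P_*S'^{-1}$ we have $d_{L'}=d_L\det((L+P_*)(L+P')^{-1})$. The last factor has no zeros. So $L$ and $L'$ have the same functions $\tau_k$, and these determine $F$.

(b) The uniform bound on the inverses shows that $(L_n+P_*)^{-1}(L+P_*)\psi-\psi_n\to0$ in $\mathcal H^1$. Hence $(L_n+P_*)^{-1}f\to(L+P_*)^{-1}f$ in $L^2$, first for a dense set of $f\in\mathcal H^{-1}$ and then for all $f$. Thus $d_{L_n}\to d_L$ pointwise and boundedly. By Vitali's theorem, the $\tau_k(L_n;\cdot)$ converge locally uniformly with all derivatives. Every limit point of $c(L_n)$ solves the equations which define $c(L)$. So $c(L_n)\to c(L)$, and $F(L_n)\to F(L)$.

(c) Let $\mathcal I=\{f\in\mathcal R;\ f(v)=0\}$. By Proposition \ref{P:dist}, $f_0\in\mathcal I$. Let $J\in\mathcal R$ be the determinant in \eqref{E:minor}, with $J=1$ if $r=0$. For $f\in\mathcal I$ and $w\in\mathcal D$, let $J_wf$ be the Jacobian determinant of $(f,f_1,\dots,f_r)$ in the directions $(w,w_1,\dots,w_r)$. Since $r$ is maximal, $J_wf\in\mathcal I$.

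For small $u\in X$, put $\tilde f(u)=f(v+u+\sum_jc_j(L_0+\hat u)w_j)$. Cramer's rule gives
\[
 \partial_w\tilde f=\widetilde{J_wf}\big/\tilde J .
\]
By induction, every iterated derivative of $\tilde f_0$ in directions from $\mathcal D$ is a linear combination, with analytic coefficients, of functions $\tilde f$ with $f\in\mathcal I$. All these vanish at $u=0$. Now $\tilde f_0(u)=F(L_0+\hat u)$, and $\mathcal D$ is dense in $C_0(B)$. So the Taylor series of $u\mapsto F(L_0+\hat u)$ vanishes. Since $\mathcal U$ is convex, (c) follows.
\end{proof}

When we apply (b), we shall use the fact that a weakly convergent sequence in $L^2$ with supports in a fixed compact set converges in the norm of $\mathcal H^{-1}$.

\section{The equation $F(L)=0$}\label{S:F}\noindent
We now enlarge, in four steps, the set on which $F$ is known to vanish. We begin by choosing the cube.

Let $\Lambda$ be an open cube of side $\ell$ whose closure lies in $B'$ and contains no nucleus. For a diffeomorphism $\Phi$ of $\mathbb R^3$ which is the identity outside $\Lambda$, let $L^\Phi$ be the pencil obtained from $L_0$ by replacing
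\[
 \gamma(x,y)\ \text{ by }\ \gamma^\Phi(x,y):=\gamma(\Phi x,\Phi y),\qquad w_j\ \text{ by }\ w_j\circ\Phi .
\]
The other terms are left unchanged. If $\Phi$ preserves volume, then $\int_\Lambda|\gamma^\Phi(x,y)|^2dx\le C\ell$ for all $y$. Moreover,
\[
 |\gamma^\Phi-\gamma|\le(1_\Lambda(x)+1_\Lambda(y))(|\gamma^\Phi|+|\gamma|),\qquad |w_j\circ\Phi-w_j|\le C\ell .
\]
The embedding $W^{1,2}(\mathbb R^3)\subset L^4(\mathbb R^3)$, used in the variable which lies in $\Lambda$, now gives
\begin{equation}\label{E:small}
 \|L^\Phi-L_0\|\le C\ell^{1/2}.
\end{equation}
It is essential that $C$ does not depend on the derivatives of $\Phi$. We fix $\Lambda$ so small that the right hand side is less than half the radius of $\mathcal U$.

Write $L_0=-\sum_i\nabla_i\cdot G_\theta(x_i)\nabla_i+V$, where $V=V(z,t)$ is a multiplication operator. Let $g$ be a symmetric matrix function such that the entries of $g-G_\theta$ belong to $C_c^\infty(\Lambda)$. Let $\rho-1\in C_c^\infty(\Lambda)$ and $u\in C_0(\Lambda)$. We put
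\[
 L^{g,u,\rho}=-\sum_i\nabla_i\cdot R\,g(x_i)\nabla_i+R(V+\hat u),\qquad R=\prod_i\rho(x_i).
\]
There is $\epsilon_0\in(0,1)$ such that these pencils lie in $\mathcal U$ when $g-G_\theta$, $u$ and $\rho-1$ have supremum norm less than $\epsilon_0$. We only consider such data.

\begin{Lem}\label{L:metric}
If $\|g-G_\theta\|_\infty$ is sufficiently small, then $F(L^{g,u,1})=0$ for all $u$ with $\|u\|_\infty<\epsilon_0$.
\end{Lem}

\begin{proof}
Call $g$ \emph{good} if the conclusion holds for it. By Lemma \ref{L:F}(c), $G_\theta$ is good. Let $g$ be good. A direct calculation gives
\[
 L^{g,u,\rho}=R^{1/2}L^{g,u+u_\rho,1}R^{1/2},\qquad u_\rho=\rho^{-1/2}\,\nabla\cdot g\nabla\rho^{1/2}.
\]
Replace $\rho$ by $1+s(\rho-1)$. For small $s$, Lemma \ref{L:F}(a) shows that $F$ vanishes at the resulting pencil. By analyticity in $s\in[0,1]$,
\begin{equation}\label{E:rho}
 F(L^{g,u,\rho})=0 .
\end{equation}

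Let $e\in\mathbb R^3$ be a unit vector, let $a\in C_c^\infty(\Lambda)$ be small, and set
\[
 \rho(x,y)=1+a(x)\cos y,\qquad h=(1-a^2)^{1/2}.
\]
With respect to $y$, the function $\rho$ has mean $1$ and harmonic mean $h$. So the function $\kappa(x,y)$ defined by $\partial_y\kappa=h/\rho-1$ and $\kappa(x,0)=0$ is periodic in $y$. We apply \eqref{E:rho} to $\rho_\epsilon(x)=\rho(x,e\cdot x/\epsilon)$. Write $y_i=e\cdot x_i/\epsilon$, and let a subscript $i$ denote evaluation at $(x_i,y_i)$. As test functions in Lemma \ref{L:F}(b) we take
\[
 \psi_\epsilon=\psi+\epsilon\sum_i\kappa_i\,\frac{e\cdot g_i\nabla_i\psi}{e\cdot g_ie}.
\]
They belong to $\mathcal H$, since the correction commutes with $S_N$. We have $Rg_i\nabla_i\psi_\epsilon=Y_i+O(\epsilon)$, where
\[
 Y_i=R\Bigl(g_i\nabla_i\psi+\Bigl(\frac{h_i}{\rho_i}-1\Bigr)\frac{e\cdot g_i\nabla_i\psi}{e\cdot g_ie}\,g_ie\Bigr).
\]
The component $e\cdot Y_i=(R/\rho_i)\,h_i\,e\cdot g_i\nabla_i\psi$ does not depend on $y_i$. Hence $\nabla_i\cdot Y_i$ is bounded as $\epsilon\downarrow0$, and it converges weakly to the divergence of the mean of $Y_i$ over $y_1,\dots,y_N$. This mean is $g^b(x_i)\nabla_i\psi$ with $b=a^2$, where
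\[
 g^b:=g-\bigl(1-\sqrt{1-b}\bigr)\frac{ge\otimes ge}{e\cdot ge}.
\]
Since $V\in L^2_{loc}$, also $R(V+\hat u)\psi_\epsilon\to(V+\hat u)\psi$ weakly in $L^2$. By Lemma \ref{L:F}(b), $g^{a^2}$ is good.

Now let $b\in C_c^\infty(\Lambda)$ be small and of arbitrary sign. Choose $\chi\in C_c^\infty(\Lambda)$ with $\chi=1$ on $\supp b$. The function $s\chi^2+s'b=\chi^2(s+s'b)$ is a smooth square if $s>|s'|\|b\|_\infty$. By analyticity in $(s,s')$, it follows that $g^b$ is good.

Finally, choose unit vectors $e_1,\dots,e_6$ such that the $e_j\otimes e_j$ span the symmetric $3\times3$ matrices. Starting from $G_\theta$, apply the construction six times, with these directions and with functions $b_1,\dots,b_6$. At a point of $\Lambda$ the result is a fixed smooth function of $(b_1,\dots,b_6)$, of the form
\[
 I-\tfrac12\sum_jb_j\,e_j\otimes e_j+O(|b|^2).
\]
By the inverse function theorem, every $g$ which is uniformly close to $G_\theta$ is obtained in this way.
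\end{proof}

Let $\mathcal G$ be the set of time one maps of smooth, time dependent, divergence free vector fields with compact support in $\Lambda$.

\begin{Lem}\label{L:flow}
For all sufficiently small $u\in C_0(\Lambda)$ and all $\Phi\in\mathcal G$, we have $F(L^\Phi+\hat u)=0$.
\end{Lem}

\begin{proof}
Let $E$ be the closure of $C_c^\infty(\Lambda;\mathbb R^3)$ in the $C^3$ norm. The diffeomorphisms form an open subset of $\mathrm{id}+E$, and on it the map $\Phi\mapsto L^\Phi$ is real analytic. Indeed, the $w_j$ are polynomials on $\Lambda$. Also, $\gamma^\Phi$ extends holomorphically to complex perturbations of $\Phi$ with small Lipschitz norm, with a bound $C_\Phi|x-y|^{-1}$, and Hardy's inequality applies.

Suppose that $\Phi-\mathrm{id}\in C_c^\infty(\Lambda;\mathbb R^3)$ is small in $E$. The unitary change of variables $x_i\mapsto\Phi(x_i)$ transforms $L^\Phi+\hat u$ into a pencil $L^{g,u',1}$. Here $g=(D\Phi\,D\Phi^T)\circ\Phi^{-1}$ on $\Lambda$, and $u'$ is uniformly close to $u$. By Lemmas \ref{L:F}(a) and \ref{L:metric}, $F(L^\Phi+\hat u)=0$.

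By density and analyticity, this function of $\Phi$ vanishes on the connected component of the identity in the open set of diffeomorphisms with $L^\Phi+\hat u\in\mathcal U$. Each $\Phi\in\mathcal G$ is joined to the identity by a path of volume preserving diffeomorphisms. By \eqref{E:small}, the path stays in this open set.
\end{proof}

The next step is the one in which the repulsion is used. We say that a real linear space $\mathcal W$ of bounded symmetric potentials is \emph{null} if $F=0$ on $(L_0+\mathcal W)\cap\mathcal U$. Since $F$ is analytic and $\mathcal U$ is convex, it suffices to check this near $0$ in each finite dimensional subspace. Let
\[
 \mathcal A=\Bigl\{a\in C_c^\infty(\Lambda);\ \int a=0\text{ and }\int a\,\Delta w_j=0\text{ for }j=1,\dots,l\Bigr\}.
\]

\begin{Lem}\label{L:two}
The span of the potentials $\hat u$ and $\hat a\hat b$, where $u\in C_0(\Lambda)$ and $a,b\in\mathcal A$, is null.
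\end{Lem}

\begin{proof}
Let $K$ be a doubly stochastic operator on $\Lambda$. This means that $(Kf)(x)=\int f(x')K(x,dx')$, with probability measures $K(x,\cdot)$, and that $K$ preserves Lebesgue measure. We let $K$ act as the identity outside $\Lambda$. By the approximation theorem of Brenier and Gangbo \cite{BG}, which holds for cubes of dimension at least $2$, there are $\Phi_n\in\mathcal G$ such that
\[
 \int_\Lambda f(x,\Phi_nx)\,dx\to\int_\Lambda\!\int_\Lambda f(x,x')K(x,dx')\,dx,\qquad f\in C(\overline\Lambda\times\overline\Lambda).
\]
It follows that $w_j\circ\Phi_n\to Kw_j$ and $\gamma^{\Phi_n}\to(K\otimes K)\gamma$ weakly in $L^2_{loc}$. For the second statement, approximate $\gamma$ in $L^2_{loc}$ by continuous functions. The error is uniform in $n$, because $\Phi_n$ preserves volume.

Let $L^K$ be obtained from $L_0$ by substituting these limits for $w_j$ and $\gamma$. It satisfies the bound \eqref{E:small}. Lemma \ref{L:flow} and Lemma \ref{L:F}(b), with $\psi_n=\psi$, give
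\begin{equation}\label{E:K}
 F(L^K+\hat u)=0
\end{equation}
for small $u$.

Let $a_1,\dots,a_n\in\mathcal A$ be linearly independent. For $s\in\mathbb R$ and a real symmetric matrix $\mu$, define on $\Lambda$
\[
 K_{s,\mu}f=(1-s)f+\frac s{|\Lambda|}\int_\Lambda f+\sum_{j,k}\mu_{jk}\,a_j\int f\,\Delta a_k .
\]
The functions $a_j$ and $\Delta a_k$ have integral zero. So $K_{s,\mu}$ is doubly stochastic if $0<s<1$ and $|\mu|$ is less than a small multiple of $s$. The pencil $L^{K_{s,\mu}}$ is a polynomial in $(s,\mu)$. Hence \eqref{E:K} holds for all small $(s,\mu)$, and we may set $s=0$.

By the definition of $\mathcal A$, we have $K_{0,\mu}w_j=w_j$. Furthermore,
\[
 \int\gamma(x,y)\,\Delta a_k(x)\,dx=-4\pi a_k(y),\qquad y\in\mathbb R^3 .
\]
This is Poisson's equation where $\zeta(y)=0$. For other $y$, both sides vanish, because $\gamma(\cdot,y)$ is harmonic in $\Lambda$. With $\Gamma_{jk}=\int a_j\Delta a_k$ we obtain
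\[
 (K_{0,\mu}\otimes K_{0,\mu})\gamma=\gamma-4\pi\sum_{j,k}(2\mu+\mu\Gamma\mu)_{jk}\,a_j\otimes a_k .
\]
The matrices $2\mu+\mu\Gamma\mu$ fill a neighborhood of $0$ in the symmetric matrices. The lemma follows, since
\[
 \sum_{i<j}\bigl(a(x_i)b(x_j)+b(x_i)a(x_j)\bigr)=\hat a\hat b-\widehat{ab}.\qedhere
\]
\end{proof}

\begin{Lem}\label{L:many}
The symmetric functions in $C_0(\Lambda^N)$ form a null space.
\end{Lem}

\begin{proof}
Let $\mathcal W$ be a maximal null space containing the space in Lemma \ref{L:two}. It is closed under uniform limits. Let $\mathcal P_d$ be the real polynomials of degree at most $d$ in the functions $\hat a$, $a\in\mathcal A$. We claim that $\hat a\,\mathcal P_d\subset\mathcal W$ for all $a\in\mathcal A$ and all $d$. This is true for $d=1$. Assume it for some $d\ge1$.

Let $a,a'\in C_c^\infty(\Lambda)$ and $q,q'\in\mathcal P_d$. With $y_i=e\cdot x_i/\epsilon$ as before, put
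\[
 u_i=a(x_i)q+a'(x_i)q',\qquad W_\epsilon=\epsilon^{-1}\sum_iu_i\cos y_i .
\]
The function $a(x)\cos(e\cdot x/\epsilon)$ satisfies the finitely many conditions defining $\mathcal A$ up to errors $O(\epsilon^\infty)$, and the same holds with $a'$. Hence there are $W'_\epsilon\in\mathcal W$ with $\|W'_\epsilon-W_\epsilon\|_\infty\to0$. The identity
\[
 \epsilon^{-1}u_i\cos y_i=e\cdot\nabla_i(u_i\sin y_i)-(e\cdot\nabla_iu_i)\sin y_i
\]
shows that $W_\epsilon$ is bounded in $\mathcal L(\mathcal H^1,\mathcal H^{-1})$, uniformly in $\epsilon$. So $F(L_0+W+sW'_\epsilon)=0$ for small $W\in\mathcal W$ and small $s$, where the smallness does not depend on $\epsilon$.

Apply this pencil to $\psi_\epsilon=(1-s\epsilon\sum_iu_i\cos y_i)\psi$. The terms of order $\epsilon^{-1}$ cancel. What remains is
\[
 (L_0+W)\psi-s^2\Bigl(\sum_iu_i\cos y_i\Bigr)^2\psi
\]
together with terms which tend to $0$ weakly in $L^2$. By Lemma \ref{L:F}(b),
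\[
 F\Bigl(L_0+W-\frac{s^2}2\sum_iu_i^2\Bigr)=0 .
\]
By analyticity, $\mathcal W+\mathbb R\sum_iu_i^2$ is null. Maximality gives $\sum_iu_i^2\in\mathcal W$. Changing the sign of $a'$ and subtracting, we find $\widehat{aa'}\,qq'\in\mathcal W$. If we take $a'=1$ on $\supp a$, this proves the claim for $2d$, and hence for all $d$.

The functions $\hat a$, $a\in\mathcal A$, are continuous on the compact space $(\Lambda\cup\{\infty\})^N/S_N$, and they separate its points. Indeed, a finite linear combination of point masses in $\Lambda$ which annihilates $\mathcal A$ is a linear combination of $1$ and the $\Delta w_j$, and so it is zero. By the Stone--Weierstrass theorem, $\mathcal W$ contains every continuous function on this space which vanishes at $(\infty,\dots,\infty)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:key}]
Put $c(U)=c(L_0+U)$. By Lemma \ref{L:many}, $F(L_0+U)=0$. So the $m$ eigenvalues of $H_\theta(v)+U+\sum_jc_j(U)\hat w_j$ in $D$ all equal one real number $\lambda(U)$. It is analytic in $U$, being equal to $\tau_1/m$. Now apply Proposition \ref{P:dist}.
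\end{proof}

\section{The count of conditions}\label{S:count}\noindent
\begin{proof}[Proof of Theorem \ref{T:main}]
Let $v\in\mathcal O_*$ and $\lambda\in D$ be such that $n_\alpha(v,\lambda)=n_\alpha(v_*,\lambda_*)$ for all $\alpha$. Suppose that $r=r(v)<\infty$. We shall prove that
\begin{equation}\label{E:goal}
 \nu(v,\lambda)\le r,\qquad\text{and}\qquad\lambda<\Sigma_\alpha(v)\ \text{ whenever }n_\alpha(v,\lambda)>0 .
\end{equation}

Let $\Lambda$, $c_j(U)$ and $\lambda(U)$ be as in Proposition \ref{P:key}. Choose a ball $\Omega\Subset\Lambda^N$ whose closure is disjoint from its images under all nontrivial permutations. In particular, it avoids the Coulomb singularities. We identify $U\in C_0(\Omega)$ with the sum of its permutations, and write
\[
 H_U=H_\theta(v)+U+\sum_jc_j(U)\hat w_j .
\]

Let $P(U)$ and $S(U)$ be the Riesz projection and the reduced resolvent of $H_U$ at $\lambda(U)$, both compressed to $L^2(\Lambda^N)\cap\mathcal H$. They are analytic in $U$, symmetric with respect to $(\cdot,\cdot)$, and commute with $S_N$. By Proposition \ref{P:dist}, $P(U)$ is also the compression of the eigenprojection of the undistorted operator. It is therefore real and nonnegative. Let $\delta(U)=(S(U)-\overline{S(U)})/2i$, where the bar denotes the complex conjugate operator. In $\Lambda^N$, the operator $H_U$ has real coefficients, and $(H_U-\lambda(U))S(U)f=f-P(U)f$. Consequently, for fixed $f$, both $P(U)f$ and $\delta(U)f$ solve the homogeneous equation in $\Lambda^N$. Their restrictions to $\Omega$ are analytic solutions in the sense of Lemma \ref{L:dens}.

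Let $Z$ be the space of real functions in $\Ran P(0)$. By unique continuation, $Z$ contains $n_\alpha$ copies of each $\alpha$, and $P(0)$ is injective on it. For $f\in Z$ consider the real function $\varphi(U)=P(U)f$. It is the restriction to $\Lambda^N$ of an eigenfunction $\varphi_\theta(U)$ of $H_U$ which is analytic in $U$.

Call a direction $\dot U\in C_0(\Omega)$ \emph{neutral} at $U$ if the derivatives of $c_1,\dots,c_r$ and $\lambda$ in this direction vanish. The neutral directions form a subspace of codimension at most $r+1$. Differentiating in such a direction gives $(H_U-\lambda(U))\dot\varphi_\theta=-\dot U\varphi$. Hence, for any two functions $\varphi,\varphi'$ of the above form,
\begin{equation}\label{E:first}
 (\varphi',\dot U\varphi)=0 .
\end{equation}
We also get $\dot\varphi+S(U)\dot U\varphi\in\Ran P(U)$. Since $\dot\varphi$ is real, this implies
\begin{equation}\label{E:golden}
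 \delta(U)\dot U\varphi\in\Ran P(U).
\end{equation}

The irreducible representations of $S_N$ are defined over $\mathbb R$. So the $S_N$-invariant symmetric tensors in $Z\otimes Z$ form a space of dimension $\nu(v,\lambda)+1$. Apply $P(U)\otimes P(U)$ to a basis of this space, and restrict to $\Omega\times\Omega$. By unique continuation the resulting kernels are linearly independent for $U=0$, and hence for small $U$. Their densities are restrictions of symmetric functions on $\Lambda^N$, so by \eqref{E:first} they annihilate all neutral directions. For every $U$, they therefore span a space of dimension at most $r+1$. Lemma \ref{L:dens} gives $\nu(v,\lambda)\le r$.

Now suppose that $n_\alpha(v,\lambda)>0$ and $\lambda\ge\Sigma_\alpha(v)$. Then $\lambda\notin\mathcal T(v)$. By Proposition \ref{P:dist} and Lemma \ref{L:rank}, $\delta(0)$ has infinite rank on $\mathcal H_\alpha$. Fix a realization of $\alpha$ by orthogonal matrices. Choose $f_s\in Z$, $1\le s\le\dim\alpha$, not all zero and transforming by these matrices, and put $\varphi_s=P(U)f_s$. Let $n=r+m^2+2$. We can choose real $f^j_s\in L^2(\Lambda^N)$, $1\le j\le n$, transforming by the same matrices, such that all the functions $\delta(0)f_s^j$ and $\varphi_s(0)$ are linearly independent. Put $E^j_s=\delta(U)f^j_s$. By unique continuation, the $n$ kernels
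\[
 \mathcal K_j=\sum_s(E^j_s\otimes\varphi_s+\varphi_s\otimes E^j_s)
\]
are linearly independent on $\Omega\times\Omega$ for small $U$. Their densities are symmetric functions on $\Lambda^N$, and
\[
 N!\int_\Omega\dot U(x)\,\mathcal K_j(x,x)\,dx=2\sum_s\bigl(f^j_s,\delta(U)\dot U\varphi_s\bigr).
\]
By \eqref{E:golden}, all the functions $\delta(U)\dot U\varphi_s$ vanish for $\dot U$ in a subspace of codimension at most $r+1+m^2<n$. So the densities are linearly dependent for every $U$. This contradicts Lemma \ref{L:dens}, and \eqref{E:goal} is proved.

By \eqref{E:goal}, if the pair $(v,\lambda)$ violates (i) or (ii), then $r(v)\ge p$. We saw in Section \ref{S:red} that these $v$ lie in countably many analytic submanifolds of codimension $p$. Finally, there are countably many lists $(n_\alpha)$. Since $X\times\mathbb R$ is separable, the set of pairs with a given nonzero list is covered by countably many of the neighborhoods $\mathcal O_*\times D$ attached to its points. Let $\mathcal N_p$ be the union of all the submanifolds obtained in this way.
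\end{proof}

\section{Applications to families of potentials}\label{S:appl}\noindent
\begin{Cor}\label{C:fam}
Assume (H1) and (H2). Let $s\mapsto v_s$ be a Lipschitz map from $[0,1]^d$ to $X$. For $v$ in a residual subset of $X$, the following holds simultaneously for all $s$: no $H_\alpha(v_s+v)$ has a non-threshold eigenvalue in its essential spectrum, and $\nu(v_s+v,\lambda)\le d$ for all $\lambda$.
\end{Cor}

\begin{proof}
The set $\mathcal N_{d+1}$ is a countable union of graphs of Lipschitz maps from a closed ball of $X_1$ into $X_2$, for various decompositions $X=X_1\oplus X_2$ with $\dim X_2=d+1$. For one such graph, consider the set of $v$ such that $v+v_s$ lies on it for some $s$. This set is closed. It meets each translate of $X_2$ in a Lipschitz image of a subset of $[0,1]^d$, which has measure zero in $X_2$. Hence it is nowhere dense.
\end{proof}

\begin{Ex}
Let $d=1$. Then $\nu\le1$ forces $n_\alpha\le1$ for every $\alpha$. Thus, after an arbitrarily small fixed potential has been added to a given path of external potentials, two discrete electronic levels with the same total spin never meet along the path. This is the non-crossing rule. Levels with different spins may cross, but only two at a time. Similarly, three levels with the same spin do not meet in generic families with fewer than five parameters.
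\end{Ex}

\begin{Ex}
Let $N=2$ and $v_0=-2/|x|$. This is the example of the introduction with the repulsion included. Corollary \ref{C:fam} shows that no finite number of parameters suffices to keep a non-threshold singlet or triplet eigenvalue embedded in its own continuum in a stable way. One arbitrarily small change of the potential in $B$ removes all such eigenvalues for all values of the parameters.
\end{Ex}

\section{Extension to eigenvalues at thresholds}\label{S:thr}\noindent
If the potential may be varied in all of $\mathbb R^3$, then for a generic potential no exception is needed at the thresholds.

\begin{Thm}\label{T:thr}
Assume (H1). Let $Y$ be a real Banach space which is continuously embedded in $L^2(\mathbb R^3)+L^\infty(\mathbb R^3)$ and contains $C_c^\infty(\mathbb R^3)$ as a dense subspace. For $v$ in a residual subset of $Y$, every eigenspace of $H(v)$ is an irreducible representation of $S_N$, and no $H_\alpha(v)$ has an eigenvalue in its essential spectrum.
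\end{Thm}

\begin{proof}
Fix $\eta>0$, small in terms of $N$. For each $\alpha$, choose a minimal orthogonal projection of type $\alpha$ in the group algebra of $S_N$. Let $\mathcal E\subset L^2(\mathbb R^{3N})$ be the range of the sum of these projections. An eigenspace is irreducible if and only if its intersection with $\mathcal E$ has dimension $1$.

The exceptional potentials are covered by countably many sets of the following two kinds. Here $T\in\mathbb N$, and $\phi,\phi'$ are unit vectors taken from suitable countable sets.
\begin{enumerate}
\item[(1)] For $\phi\in\mathcal H_\alpha$: those $v$ for which $H_\alpha(v)$ has an eigenvalue in $\sigma_{ess}(H_\alpha(v))\cap[-T,T]$, with an eigenfunction at distance at most $\eta$ from $\phi$.
\item[(2)] For orthogonal $\phi,\phi'\in\mathcal E$: those $v$ for which some eigenvalue in $[-T,T]$ has eigenfunctions in $\mathcal E$ at distance at most $\eta$ from $\phi$ and from $\phi'$.
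\end{enumerate}
The map $v\mapsto H(v)$ is continuous from $Y$ to $\mathcal L(W^{2,2},L^2)$. By weak compactness of the eigenfunctions and upper semicontinuity of the essential spectrum, these sets are closed.

Suppose that one of them, $\mathcal C$, has an interior point. We may take this point in $C_c^\infty(\mathbb R^3)$. Choose $w\in C_c^\infty(\mathbb R^3)$ with $0\le w\le1$ and $\|(\hat w-N)\phi\|\le\eta$. Let $B$ be a ball containing the supports of $w$ and of the interior point. By the closed graph theorem, the closure $X$ of $C_c^\infty(B)$ in the $C^k$ norm is continuously embedded in $Y$ if $k$ is large. So $\mathcal C\cap X$ has nonempty interior in $X$.

By Theorem \ref{T:main}, for $v\in\mathcal C\cap X$ outside the meager set $\mathcal N_1$, the eigenvalue in (1) or (2) is a threshold. Such $v$ are covered by countably many closed sets $\mathcal C_{n,\chi}$, where $0\le n<N$ and $\chi$ is a unit vector in $L^2(\mathbb R^{3n})$. The set $\mathcal C_{n,\chi}$ consists of those $v\in X$ for which $H(v)$ and $H^{(n)}(v)$ have a common eigenvalue in $[-T,T]$, with eigenfunctions $\varphi$ and $\psi$ satisfying $\|\varphi-\phi\|\le\eta$ and $\|\psi-\chi\|\le\eta$.

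Suppose that $v$ and $v+tw$ both belong to $\mathcal C_{n,\chi}$, where $t\ne0$. Marking the data for $v+tw$ with primes, we have
\[
 \frac{\langle\varphi',\hat w\varphi\rangle}{\langle\varphi',\varphi\rangle}
 =\frac{\lambda'-\lambda}t
 =\frac{\langle\psi',\sum_{i\le n}w(x_i)\psi\rangle}{\langle\psi',\psi\rangle}.
\]
The left hand side is $N+O(\eta)$, while the right hand side has modulus at most $n+O(\eta)$. The constants depend only on $N$, so this is impossible. Thus $\mathcal C_{n,\chi}$ meets each line parallel to $w$ at most once, and it is nowhere dense. It follows that $\mathcal C\cap X$ is meager in $X$, which contradicts Baire's theorem.
\end{proof}

Our results do not decide what happens for one given potential, such as $v=0$. They also leave open the cases where only radial potentials, or only the charges and positions of the nuclei, may be varied.

\end{document}
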